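\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\p}{\partial}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Exotic knots and configurations of spheres in the 4--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many $2$--spheres in the standard $4$--sphere that are topologically isotopic and smoothly inequivalent. Taking satellites, we obtain exotic Brunnian links with any number of components, exotic twins with unknotted components, and exotic actions of $\Z_k\oplus\Z_l$ on $S^4$.
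\end{abstract}
\maketitle

\section{Introduction}
A configuration in a $4$--manifold is, for us, a finite union of embedded closed oriented surfaces meeting in transverse double points. Kim and Ruberman~\cite{KR} used double point surgery to find infinite families of two-component configurations that are topologically equivalent and smoothly distinct, although corresponding components are smoothly equivalent. Their examples start from a symplectic configuration, so the ambient manifold has $b_2^+>0$. We show that the same phenomenon occurs for spheres in $S^4$, with any number of components, including one.

\begin{thm}\label{t:config}
For every $r\geq 1$ there is a family $\Sigma^{(n)}$, $n\in\N$, of smooth configurations of $r$ disjoint $2$--spheres in the standard $S^4$ such that
\begin{enumerate}
\item $(S^4,\Sigma^{(m)})$ and $(S^4,\Sigma^{(n)})$ are not diffeomorphic for $m\neq n$;
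\item every proper subconfiguration of $\Sigma^{(n)}$ is smoothly isotopic to an unlink;
\item all of the $\Sigma^{(n)}$ are topologically ambiently isotopic.
\end{enumerate}
For $r=1$ the knots may be chosen topologically isotopic to the $3$-twist spun trefoil. For $r=2$ there is also such a family in which the two spheres meet transversally in two points.
\end{thm}

\begin{remark}
No condition on orientations or on the order of the components is imposed in (i). The theorem falls short of disproving the smooth unknotting conjecture. Our knots have group $Q_8\rtimes\Z$, where $Q_8$ is the quaternion group, and the construction depends on the torsion in this group. We also do not treat connected surfaces of positive genus.
\end{remark}

Exotic nonorientable surfaces in $S^4$ go back to Finashin, Kreck and Viro~\cite{FKV}. Miyazawa~\cite{Miy} found exotic projective planes using a degree invariant from real Seiberg--Witten theory, and Bohm and Montague~\cite{BM} recently obtained many more from satellite formulas for that invariant. Exotic links with Brunnian properties are known in the $4$--ball~\cite{HKK} and in closed manifolds with $b_2>0$~\cite{AKMR,BBMT,HKK,Mal}. To our knowledge, Theorem~\ref{t:config} gives the first exotic $2$--knots and $2$--links in the standard $S^4$.

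Following Fintushel, Stern and Sunukjian~\cite{FSS}, Kim and Ruberman also produced exotic $\Z_k\oplus\Z_l$-actions, for coprime $k$ and $l$, on a manifold depending on $k$ and $l$. (See~\cite{JT} for recent work on exotic involutions.) In Section~\ref{S:actions} we remove the arithmetic hypothesis and take the manifold to be $S^4$.

\begin{thm}\label{t:action}
Let $G\subset SO(5)$ be a finite group containing an element whose fixed set in $S^4$ is a $2$--sphere. Then the standard $S^4$ carries infinitely many effective smooth $G$-actions that are topologically equivalent and pairwise smoothly inequivalent. In particular, for all $k,l\geq2$ there are such actions of $\Z_k\oplus\Z_l$ whose singular set is a pair of spheres meeting in two points.
\end{thm}

The construction removes a neighborhood of a loop of order $4$ from a knot complement and inserts the exterior of a $2$--knot $K$. Cappell and Shaneson~\cite{CS} built their exotic $\R P^4$ by an operation of this type, and its effect on knot groups was studied by Kanenobu~\cite{Kan}. Our model is Miyazawa's argument, which uses a knot of degree $3$ whose group becomes cyclic when the square of the meridian is killed. In a knot complement, the spin structures needed to define the degree come from homomorphisms to $\Z_4$, and these cannot be odd on a loop of order $2$. The main new ingredient is therefore a knot $K\subset S^4$ of degree $3$ whose group becomes cyclic when only the \emph{fourth} power of the meridian is killed. We detect the inserted copies of its exterior in irregular covering spaces.
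\\[1ex]
{\bf Conventions:}
Manifolds and embeddings are smooth unless we say otherwise, and all manifolds are orientable. We write $\nu(\Sigma)$ for a regular neighborhood and $E(\Sigma)$ for the exterior. A loop is an embedded circle in the interior of a $4$--manifold; recall that homotopic loops are isotopic. If $\p Q=T^3$ and $e\in H_1(\p Q)$ is primitive, then $Q(e)$ denotes $Q\cup T^2\times D^2$, with $\p D^2$ attached along $e$. We use without comment that $S^1\times S^2$ has finitely many isotopy classes of diffeomorphisms, all of which extend over $S^1\times D^3$~\cite{Glu}.

\section{Satellites and twins}\label{S:sat}
We begin with the pieces that will replace neighborhoods of loops.

\begin{definition}
A \emph{block} is a compact connected spin $4$--manifold $B$ with $\p B=S^1\times S^2$, together with a map $f\colon B\to S^1\times D^3$ that is the identity on the boundary, such that the induced infinite cyclic cover of $B$ has the real homology of a point.
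\end{definition}

The exterior of a fibered $2$--knot whose fiber is a punctured rational homology sphere is a block. So is the $e$-fold cyclic cover, determined by $f$, of any block. To \emph{insert} $B$ along a framed loop in $W$ is to replace its neighborhood $S^1\times D^3$ by $B$. If $w$ is a union of disjoint framed loops, then $W(w,B)$ denotes the result of inserting a copy of $B$ along each of them. The maps $f$ define a \emph{collapse} from the new manifold to $W$.

\begin{lemma}\label{L:block}
Let $W'$ be obtained from $W$ by inserting blocks.
\begin{enumerate}
\item The collapse is onto on $\pi_1$, and is an isomorphism on homology with coefficients in any local system of real vector spaces on $W$.
\item If $W$ is spin, so is $W'$. If $W$ is a block, so is $W'$.
\item A finite cover $\widetilde W\to W$ pulls back to a cover of $W'$. This is obtained from $\widetilde W$ by inserting, along each lifted loop of covering degree $e$, the $e$-fold cyclic cover of the corresponding block.
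\end{enumerate}
\end{lemma}
\begin{proof}
Removing loops does not change $\pi_1(W)$, which gives the surjectivity. Each $f$ is a chain equivalence over $\R[\Z]$, so the rest of (i) follows from the Mayer--Vietoris sequence. Both spin structures on $\p B$ extend over $B$, since $H^1(B;\Z_2)\to H^1(\p B;\Z_2)$ is onto. Together with (i) this gives (ii). Part (iii) is immediate from the construction.
\end{proof}

A loop in $S^4$ is the core of the first piece in a standard decomposition $S^4=S^1\times D^3\cup D^2\times S^2$, and we always frame it using such a decomposition. Inserting the exterior of a $2$--knot $K$ then gives $E(K)\cup\nu(K)=S^4$. Disjoint loops in $S^4$ lie in disjoint balls, so $S^4(w,E(K))$ is the standard $S^4$ for any union of loops $w$. A configuration $\Sigma\subset S^4-\nu(w)$ thus determines a new configuration $\Sigma(w,K)\subset S^4$, the \emph{satellite}. Its exterior is $E(\Sigma)(w,E(K))$.

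\begin{lemma}\label{L:trivial}
If the loop $w$ is null-homotopic in $S^4-\Sigma$, then $(S^4,\Sigma(w,K))$ is diffeomorphic to $(S^4,\Sigma)$.
\end{lemma}
\begin{proof}
The loop lies in a ball that misses $\Sigma$. So the insertion is a connected sum, away from $\Sigma$, with $S^4(w,E(K))=S^4$.
\end{proof}

To recognize the $4$--sphere in the next section we need a case of Montesinos' theorem on diffeomorphisms of the neighborhood of a twin~\cite{Mon}. We include the proof.

\begin{lemma}\label{L:twin}
Suppose that $\p Q=T^3$ and that $e,g$ are part of a basis of $H_1(\p Q)$. For suitable framings, surgery on the loop $g$ in $Q(e)$ and surgery on the loop $g$ in $Q(e+2g)$ yield diffeomorphic manifolds.
\end{lemma}
\begin{proof}
Use coordinates $(\alpha,\beta,z)$ on $T^2\times D^2\subset Q(e)$ in which $g$ is the $\alpha$-circle. Move $g$ to $\{\beta=0,\,z=0\}$ and do surgery with the product framing. This turns $T^2\times D^2$ into a manifold $P$. The rotations $R_t$ of the coordinate $\alpha$ extend over the attached $D^2\times S^2$, and $z$ extends as an invariant function that is constant on the $D^2$ factor. The zero set of $z$ in $P$ is a sphere $S$. It has a neighborhood $S\times\{|z|\leq\epsilon\}$ on which $R_t$ rotates $S$ about an axis.

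The formula $x\mapsto R_{2\arg z(x)}(x)$ defines a diffeomorphism of $P-S$. Near $S$ it is given by twice a loop in $SO(3)$, which is null-homotopic. So it can be altered near $S$ to give a diffeomorphism of $P$. On $\p P$ it fixes $g$ and takes $e$ to $e+2g$. Regluing $P$ by this map therefore does not change $Q\cup P$, and it exhibits $Q\cup P$ as surgery on $g$ in $Q(e+2g)$.
\end{proof}

\section{A knot and its fundamental group}\label{S:pi1}
Let $J$ be the $(-2,3,7)$ pretzel knot, in its usual form as the closure of the $3$-braid
\[
(\sigma_1\sigma_2)^5\sigma_1^2=(\sigma_1\sigma_2)^6\,\sigma_2^{-1}\sigma_1 .
\]
Let $Y$ be the double cover of $S^3$ branched along $J$, let $\iota$ be the covering involution, and let
\[
M=(S^1\times Y)\big/(\theta,y)\sim(\theta+\pi,\iota y)
\]
be its mapping torus. By Zeeman's theorem~\cite{Zee}, $M$ is the result of surgery on the $2$-twist spin of $J$. We now find a second knot with the same surgery. Knots obtained in this way, by changing the section of a mapping torus, appear in the work of Plotnick~\cite{Plo} and Litherland~\cite{Lit}.

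\begin{proposition}\label{P:K}
The manifold $Y$ is an integral homology sphere, and the bundle $M\to S^1$ has a section $g$ such that
\begin{enumerate}
\item $M-\nu(g)$ is the exterior of a $2$--knot $K$ in the standard $S^4$, with meridian $g$;
\item $\pi_1(E(K))/\langle\!\langle g^4\rangle\!\rangle\cong\Z_4$, generated by $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
The closure of $\sigma_2^{-1}\sigma_1$ is an unknot. Its double branched cover is $S^3$, and the covering involution, also written $\iota$, is a rotation. The braid axis lifts to a genus one fibered knot whose monodromy is a product of opposite Dehn twists on two curves meeting once. This is the figure-eight knot. Let $E$ be its exterior, with meridian $\mu$ and longitude $\lambda$. The fibration $p\colon E\to S^1$ satisfies $p\circ\iota=p$, and $\iota$ acts on $\p E$ as translation by half of $\lambda$.

Doing $-1/2$ surgery on the braid axis adds two full twists and turns the unknot into $J$. The surgery slope lifts to $\mu-\lambda$. Hence $Y$ is $-1$ surgery on the figure-eight knot, so it is a homology sphere, and the two involutions agree on $E$.

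Let $Q\subset M$ be the image of $S^1\times E$, and let $s$ be the image of a circle $S^1\times\{y\}$ with $y\in\p E$. Then $H_1(\p Q)$ has a basis $g,\mu,\lambda$, where
\begin{equation}\label{E:g}
2g=s+\lambda .
\end{equation}
A straight loop in the class $g$ is a section of $M=Q(\mu-\lambda)$.

By Lemma~\ref{L:twin} and~\eqref{E:g}, some surgery on $g$ in $M$ agrees with a surgery on $g$ in $Q(\mu+s)$. The map $(\theta,x)\mapsto(\theta-p(x),x)$ descends to a diffeomorphism of $Q$. It fixes the classes $s$, $\lambda$ and $g$, and it takes $\mu+s$ to $\mu$. Now $Q(\mu)$ is the mapping torus of a rotation of $S^3$, so it is $S^1\times S^3$, and $g$ generates its fundamental group. Surgery on such a loop gives $S^4$ with either framing. The belt sphere of the surgery on $M$ is therefore a knot $K\subset S^4$, which proves (i).

For (ii), note that $\pi_1(E(K))=\pi_1(M)$ is generated by $\pi_1(Y)$ and $g$. The element $s$ is central, being an orbit of a circle action on $M$. Let $\Gamma$ be the image of $\pi_1(Y)$ in the quotient by $g^4$. By~\eqref{E:g} we have $g^4=s^2\lambda^2$, so $\mu^2=\lambda^2=s^{-2}$ is central in $\Gamma$. The figure-eight group is generated by two conjugates of $\mu$. Hence $\Gamma$ modulo its center is generated by two elements of order at most two, and so $\Gamma$ is solvable. It is also perfect, and therefore trivial. The quotient is thus generated by $g$, which has order $4$ because it generates $H_1(M)=\Z$.
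\end{proof}

From now on $K$ denotes this knot. It is fibered with fiber the punctured $Y$, so $E(K)$ is a block.

\section{Examples}\label{S:examples}
Let $F$ be the $3$-twist spun trefoil. By~\cite{Zee}, $E(F)$ is the mapping torus of a diffeomorphism of period $3$ of $(S^3/Q_8)^\circ$, the complement of an open ball in $S^3/Q_8$. In particular $E(F)$ is a block with group $Q_8\rtimes\Z$. Fix an element $\gamma\in Q_8$ of order $4$, let $\gamma^{(n)}$ be a union of $n$ disjoint loops in $E(F)$ representing $\gamma$, and put
\[
F_n=F(\gamma^{(n)},K).
\]
Thus $F_0=F$, and each $E(F_n)$ is a block by Lemma~\ref{L:block}. All of our configurations will be satellites $\Sigma(w,F_n)$. The following condition on $w$ will allow us to tell them apart.

\begin{definition}\label{D:visible}
Let $W$ be a compact connected $4$--manifold whose boundary is a possibly empty union of copies of $S^1\times S^2$.
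\begin{enumerate}
\item A \emph{$d$-closure} of $W$ is a closed manifold obtained from a connected $d$-fold cover of $W$ by attaching $S^1\times D^3$ or $D^2\times S^2$ to each boundary component.
\item A class $\chi\in H^1(N;\Z_4)$ is \emph{acyclic} if $H_*(N;\R_\chi)=0$, where $\R_\chi$ is the local system with monodromy $(-1)^\chi$.
\item A union of disjoint loops $w\subset W$ is \emph{$d$-visible} if some $d$-closure of $W$ is spin and has an acyclic class that is odd on a component of the preimage of $w$ whose covering degree is divisible by $3$.
\end{enumerate}
\end{definition}

By the K\"unneth theorem, a class on a product with $S^1$ is acyclic whenever it is odd on the circle factor.

\begin{example}\label{E:links}
Let $U_r$ be the $r$-component unlink, whose group is free on meridians $x_1,\dots,x_r$. Let $w_r\subset E(U_r)$ be a loop representing the word
\[
w_1=x_1,\qquad w_r=x_rw_{r-1}x_r^{-1}w_{r-1}^{-1}.
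\]
It becomes null-homotopic when any component of $U_r$ is deleted. The satellites along $w_r$ are iterated Bing doubles; compare~\cite{HKK}, where Bing doubling is used for links in the $4$--ball.

We claim that $w_r$ is $3\cdot2^{r-1}$-visible. For $r=1$, close up the triple cover of $E(U_1)=S^1\times D^3$ to get $S^1\times S^3$. For $r>1$, the double cover of $S^4$ branched along the last component is $S^4$. The other components lift to an unlink with meridians $x_i$ and $x_rx_ix_r^{-1}$, $i<r$. Keep only the spheres with meridians $x_i$. This exhibits $E(U_{r-1})$ as a double cover of $E(U_r)$ with some boundary components filled by $D^2\times S^2$. So any $d$-closure of $E(U_{r-1})$ is a $2d$-closure of $E(U_r)$. Since $w_r$ has a lift of degree one that is homotopic in $E(U_{r-1})$ to $w_{r-1}^{-1}$, the claim follows by induction.
\end{example}

\begin{example}\label{E:twins}
Let $S_1\cup S_2\subset S^4$ be obtained from the standard twin by $1$-twisted double point surgery using the trefoil $3_1$, as in~\cite[\S2]{KR}. The spheres meet in two points. The exterior is $Q'=S^1\times E(3_1)$, and the meridians are $\mu_1=\mu$ and $\mu_2=s+\mu$, where now $\mu$ is the meridian of the trefoil and $s$ is the circle factor. The sphere $S_2$ is unknotted, and so is $S_1$, which is a $1$-twist spin~\cite{Zee}. Let $w\subset Q'$ be a nonseparating curve on a fiber of the trefoil. It is null-homologous in $Q'$, and hence null-homotopic in the complement of either sphere.

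We claim that $w$ is $18$-visible in the closed manifold $Q'(\mu_2+5\mu_1)=Q'(s+6\mu)$. This manifold is the mapping torus of a generating covering transformation of $Y_6$, the $6$-fold cyclic branched cover of the trefoil. So it is covered with degree $6$ by $S^1\times Y_6$. The monodromy of the trefoil has order $6$ on homology, so $H_1(Y_6)=\Z^2$, and $w$ lifts to a loop in $\{\theta\}\times Y_6$ carrying a primitive class. Choose $\xi\in H^1(Y_6;\Z)$ with value $1$ on this lift, and let $Y'\to Y_6$ be the triple cover determined by $\xi$. On the spin manifold $S^1\times Y'$, take the sum of $\xi/3$ and the generator of $H^1(S^1)$, reduced modulo $4$. This class is acyclic, and is odd on a component of the preimage of $w$ of degree $3$.
\end{example}

\begin{example}\label{E:sums}
The meridian of any $2$--knot $K_0$ is $d$-visible in $E(K_0)$ for $d=3\cdot 2^j$ with $j$ large. Close up the $d$-fold cyclic cover with $S^1\times D^3$, and reduce the natural map to $\Z$ modulo $4$. The real homology of the infinite cyclic cover is finite dimensional. By the Wang sequence, our class is acyclic unless the generating covering transformation has an eigenvalue $t$ with $t^d=-1$. Such a $t$ has order divisible by $2^{j+1}$, so there is none when $j$ is large.
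\end{example}

\section{Topological classification}\label{S:top}
We use three results from~\cite{FQ}. Every homology $3$--sphere bounds a compact contractible topological $4$--manifold; a homotopy $4$--sphere is homeomorphic to $S^4$; and a $5$--dimensional topological $s$-cobordism with virtually cyclic fundamental group is a product, relative to a given product structure on its sides.

\begin{theorem}\label{T:top}
Let $W$ be a compact connected $4$--manifold with virtually cyclic fundamental group, and let $w$ be a union of disjoint loops, each of order $4$ in $\pi_1(W)$. Then there is a homeomorphism $W(w,E(K))\to W$ that is the identity on the boundary.
\end{theorem}
\begin{proof}
Suppose first that $w$ is a single loop, and write $W'=W(w,E(K))$. By van Kampen's theorem, $\pi_1(W')$ is obtained from $\pi_1(W)*\pi_1(E(K))$ by setting $w=g$. So $g^4=1$, and by Proposition~\ref{P:K} the image of $\pi_1(E(K))$ is generated by $w$. The map $\pi_1(W)=\pi_1(W-\nu(w))\to\pi_1(W')$ is therefore onto. The collapse is a left inverse, so both maps are isomorphisms.

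Let $\Delta$ be a contractible topological manifold bounded by $Y$. The homotopy sphere $\Delta\cup_\iota-\Delta$ bounds a $5$--ball. Viewing this ball as an $h$-cobordism relative to the boundary, we see that $\iota$ extends to a homeomorphism of $\Delta$. Let $V$ be the mapping torus of the extension. Then $\p V=M=E(K)\cup\nu(g)$. The inclusion $\nu(g)\to V$ is a homotopy equivalence, and it is simple because $\mathrm{Wh}(\Z)=0$.

Attach $V$ to $W\times[0,1]$ by identifying $\nu(g)$ with $\nu(w)\times\{1\}$. This gives a cobordism $Z$ from $W$ to $W'$ that is a product along $\p W$. By the sum formula for torsion, $W\to Z$ is a simple homotopy equivalence. By the first paragraph, $W'\to Z$ is an isomorphism on $\pi_1$, and by duality $H_*(Z,W';\Z[\pi_1])=0$. So $Z$ is an $s$-cobordism, and hence a product.

Since the collapse is an isomorphism on $\pi_1$, any further loops still have order $4$ in $W'$. The general case follows by induction.
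\end{proof}

\begin{corollary}\label{C:top}
There are homeomorphisms $E(F_n)\to E(F)$ that are the identity on the boundary. For any $\Sigma$ and $w$, the satellites $\Sigma(w,F_n)$ are all topologically ambiently isotopic.
\end{corollary}
\begin{proof}
The first statement is Theorem~\ref{T:top} for $W=E(F)$. Extending by the identity gives an orientation-preserving homeomorphism of $S^4$ that takes $\Sigma(w,F_n)$ to $\Sigma(w,F)$. Any such homeomorphism is isotopic to the identity, by Quinn's annulus theorem~\cite{FQ} and the Alexander trick.
\end{proof}

\section{Smoothly knotted configurations}\label{S:smooth}
We first recall Miyazawa's degree~\cite{Miy}. We allow free involutions, in which case the equations are those of Nakamura~\cite{Nak}.

\begin{definition}
An \emph{admissible manifold} is a closed connected oriented $4$--manifold $X$ of signature zero, together with an orientation-preserving involution $\tau$ that acts trivially on $H^*(X;\R)$, and a spin structure to which $\tau$ has a lift $\tilde\tau$ with $\tilde\tau^2=-1$.
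\end{definition}

Choose an invariant metric, with scalar curvature $\kappa$ and Dirac operator $\mathcal D$. Composing $\tilde\tau$ with the quaternionic structure gives an antilinear involution $I$ of the spinor bundles. Throughout, spinors are $I$-invariant, and forms are imaginary and satisfy $\tau^*a=-a$. For $u=(a,\phi)$, where $a$ is a $1$-form and $\phi$ is a positive spinor, put
\[
\Phi(u)=\bigl(d^*a,\ d^+a-q(\phi),\ \mathcal D\phi+a\cdot\phi\bigr).
\]
Here $q$ is the usual quadratic map, for which $|q(\phi)|$ is a positive multiple of $|\phi|^2$. We normalize it so that the Weitzenb\"ock formula gives, in $L^2$ norms,
\begin{equation}\label{E:energy}
\|\Phi(u)\|^2=\|d^*a\|^2+\|d^+a\|^2+\|(\nabla+a)\phi\|^2+\|q(\phi)\|^2+\tfrac14\int\kappa|\phi|^2 .
\end{equation}

Regard $\Phi$ as a map from $L^p_1$ to $L^p$, for some $p>4$. It is the sum of a linear Fredholm operator and a compact map. The operator $d^*+d^+$ is invertible because there is no anti-invariant cohomology, and $\mathcal D$ has real index $-\mathrm{sign}(X)/8=0$. At a zero of $\Phi$ the maximum principle bounds $|\phi|$ in terms of $\kappa$, and elliptic estimates then bound $u$. So $\Phi$ has a Leray--Schauder degree on a large ball, defined up to sign, and we write $\deg X$ for its absolute value. The bounds are uniform along a path of metrics, so $\deg X$ does not depend on the metric. It does not depend on the sign of $\tilde\tau$ either, since multiplication by $i$ intertwines $I$ and $-I$.

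The map $\Phi$ commutes with $\phi\mapsto-\phi$ and is a linear isomorphism on the fixed subspace. Since the degree of a $\Z_2$-map is congruent modulo $2$ to its degree on the fixed set, \emph{$\deg X$ is odd}. If $\kappa>0$, then $\mathcal D$ is invertible and~\eqref{E:energy} shows that $0$ is the only zero, so $\deg X=1$.

Miyazawa works on the slice $d^*a=0$. This gives the same degree, because $d^*$ maps exact anti-invariant $1$-forms isomorphically onto anti-invariant functions. We need one of his computations; in fact all that matters is that the value is not $1$.

\begin{theorem}[{Miyazawa~\cite[\S4]{Miy}}]\label{T:miy}
The double cover of $S^4$ branched along the $2$-twist spin of the $(-2,3,7)$ pretzel knot, with its covering involution and its unique spin structure, has degree $3$.
\end{theorem}

\subsection{A product formula}
Give $H=S^1\times S^2$ the free involution that rotates the circle by $\pi$. The next proposition is a relative of the gluing formulas in~\cite{Miy,MPT,BM}. We prove the version we need directly, using Bauer's method of permuting three necks~\cite{Bau}.

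\begin{proposition}\label{P:product}
Suppose that the four manifolds $X_{ij}=X_i^-\cup_HX_j^+$, $i,j\in\{1,2\}$, are admissible, with involutions, spin structures and lifts obtained by gluing given ones on the pieces. Then
\[
\deg X_{11}\cdot\deg X_{22}=\deg X_{12}\cdot\deg X_{21}.
\]
\end{proposition}
\begin{proof}
Let $\cX=X_{11}\sqcup X_{22}\sqcup X_{22}$ and $\cX'=X_{12}\sqcup X_{22}\sqcup X_{21}$, with maps $\Phi$ and $\Phi'$. The degree is multiplicative under disjoint union and $\deg X_{22}\neq0$, so it suffices to show that $\Phi$ and $\Phi'$ have the same degree. Give each component a product neck $[-3T,3T]\times H$ of positive scalar curvature, keeping the metric fixed elsewhere. Thus $\cX'$ is obtained from $\cX$ by cutting the three necks and reconnecting them cyclically. On the necks we regard $u$ as a triple of sections over one cylinder. Call $[-T,T]\times H$ the \emph{middle}, and let $\|u\|_*$ be the supremum of $|u|$ there. All constants below are independent of $T$, which is assumed large.

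\emph{Step 1: two inequalities.} The anti-invariant cohomology of $H$ vanishes, and by Mayer--Vietoris so does that of each $X_i^\pm$. Hence $d^*+d^+$ is invertible on $\R\times H$, and is Fredholm on each $X_i^\pm$ with a cylindrical end attached. It is injective there, since an $L^2$ element of the kernel decays exponentially, is closed, and so is the differential of a decaying anti-invariant harmonic function. Patching with slowly varying cutoff functions, as in~\cite[Chapter 3]{Don}, gives $\|a\|\leq C\|(d^*+d^+)a\|$ on $\cX$ and on $\cX'$. In~\eqref{E:energy} we have $\kappa>0$ on the necks. The rest of the manifold is fixed, and there the quartic term dominates any quadratic one up to an additive constant. It follows that
\begin{align}
\|u\|^2&\leq C_0\bigl(1+\|\Phi(u)\|^2\bigr)&&\text{for all }u,\label{E:one}\\
\|u\|^2&\leq C_0\|\Phi(u)\|^2&&\text{for $u$ supported in the necks.}\label{E:two}
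\end{align}
Fix $\eta>0$ with $C_0\eta^2\leq1/2$.

\emph{Step 2: approximate solutions.} Call $u$ an approximate solution if either $\Phi(u)=0$, or else $\|u\|_*\leq1$, $\Phi(u)=0$ outside the middle, and $|\Phi(u)|\leq\eta|u|$ in the middle. We claim that for each $T$ these form a bounded set, and that $\|u\|_*\to0$ uniformly as $T\to\infty$.

By~\eqref{E:one}, $\|u\|^2\leq2C_0$. At a maximum of $|\phi|$, either $|u|\leq1$ or the equations hold nearby, so $|\phi|\leq C$ everywhere. Then $(d^*+d^+)a$ is bounded pointwise. Interior elliptic estimates bound first $a$ and then $\phi$ in $L^p_1$ on every ball of a fixed radius. So the set is bounded, and $u$ satisfies a uniform H\"older bound.

Since $\|u\|^2\leq2C_0$, each of $[-3T,-T]$ and $[T,3T]$ contains a unit interval over which $\int|u|^2\leq C/T$. Let $v=\beta u$, where $\beta$ is a cutoff function that equals $1$ between these intervals and falls to $0$ across them. Then $|\Phi(v)|\leq\eta|v|$ in the middle, $|\Phi(v)|\leq C|u|$ over the two intervals, and $\Phi(v)=0$ elsewhere. By~\eqref{E:two}, $\|v\|^2\leq\frac12\|v\|^2+C/T$. So the $L^2$ norm of $u$ on the middle tends to zero, and the H\"older bound gives the claim. The same argument applies on $\cX'$.

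\emph{Step 3: the homotopy.} A cyclic permutation of three coordinates lies in $SO(3)$. Choose a path $R(t)$ in $SO(3)$ that is the identity for $t\leq-T$, is the permutation reconnecting the necks for $t\geq T$, and has $|R'|\leq C/T$. Applying $R(t)$ to triples on the necks, and the identity elsewhere, gives linear isomorphisms $\mathcal R$ from sections over $\cX$ to sections over $\cX'$. They preserve $\|\cdot\|_*$. We have $\mathcal R^{-1}\Phi'\mathcal R=\Phi+\mathcal E$, where $\mathcal E(u)$ involves no derivatives of $u$, is supported in the middle, and satisfies
\[
|\mathcal E(u)|\leq C_1\bigl(T^{-1}+|u|\bigr)|u| .
\]
Choose $\epsilon\in(0,1)$ with $C_1\epsilon<\eta$. Then take $T$ so large that $C_1(T^{-1}+\epsilon)\leq\eta$ and that all approximate solutions on $\cX$ and $\cX'$ have $\|u\|_*<\epsilon$. For $\rho\in[0,1]$, every zero of $\Phi+\rho\,\mathcal E$ in the set $\{\|u\|_*\leq\epsilon\}$ is an approximate solution. These zeros are therefore bounded and avoid the boundary of the set. For $\rho=0$ and $\rho=1$ the set contains all the zeros. Homotopy invariance of the degree completes the proof.
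\end{proof}

The double cover $\widetilde M=S^1\times Y$ of $M$ has two spin structures. One is pulled back from $M$, and the other makes $\widetilde M$ admissible. Write the manifold of Theorem~\ref{T:miy} as $X_1^-\cup X_1^+$, where $X_1^+=D^2\times S^2$ is a neighborhood of the fixed sphere, and take $X_2^\pm=S^1\times D^3$. Then $X_{12}=\widetilde M$, while $X_{21}=S^4$ and $X_{22}=S^1\times S^3$ have invariant metrics of positive scalar curvature. Hence
\begin{equation}\label{E:three}
\deg\widetilde M=3,
\end{equation}
as also follows from~\cite[Proposition 7.3]{MPT}. This holds for both orientations, since $(\theta,y)\mapsto(-\theta,y)$ commutes with the involution.

\subsection{Covering spaces}
For a closed connected $4$--manifold $N$, let $\delta(N)$ be the largest degree of an admissible manifold that double covers $N$ with $\tau$ as covering involution, and let $\delta(N)=0$ if there is none. Both orientations are allowed. There are only finitely many covers and spin structures to consider. Likewise, a manifold $W$ as in Definition~\ref{D:visible} has only finitely many $d$-closures up to diffeomorphism. So
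\[
\delta_d(W)=\max\bigl(\{0\}\cup\{\delta(N): N\text{ is a $d$-closure of }W\}\bigr)
\]
is a finite diffeomorphism invariant of $W$.

\begin{lemma}\label{L:count}
Let $N$ be a closed connected spin $4$--manifold with an acyclic class $\chi$. Suppose that $N$ contains $n$ disjoint copies of $E(K)$, and that $\chi$ is odd on the meridian of each. Then $\delta(N)\geq3^n$.
\end{lemma}
\begin{proof}
Let $X\to N$ be the double cover defined by $\chi$ modulo $2$. Acyclicity says that $X$ is connected and that $\tau$ acts trivially on $H^*(X;\R)$. So $\mathrm{sign}(X)$ equals both $\mathrm{sign}(N)$ and $2\,\mathrm{sign}(N)$, and it vanishes. The $\Z_4$-cover of $N$ is a double cover of $X$. It defines a real line bundle on $X$ to which $\tau$ lifts with square $-1$. Twisting the pulled-back spin structure by this bundle makes $X$ admissible.

Replace one copy of $E(K)$ by $S^1\times D^3$ to get $N'$. The spin structure and $\chi$ extend over the new piece, and $\chi$ remains acyclic by Lemma~\ref{L:block}. So $N'$ has an admissible double cover $X'$. Since $\chi$ is odd on the meridian, the preimage of $\p E(K)$ is $H$. Apply Proposition~\ref{P:product} with $X_{11}=X$, with $X_1^-$ the preimage of $E(K)$, and with $X_2^\pm=S^1\times D^3$. Then $X_{12}=\widetilde M$, $X_{21}=X'$ and $X_{22}=S^1\times S^3$, so $\deg X=3\deg X'$ by~\eqref{E:three}. Repeating this for the other copies shows that $\deg X$ is $3^n$ times an odd number.
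\end{proof}

\begin{theorem}\label{T:smooth}
If $w\subset W$ is $d$-visible, then $\delta_{2d}\bigl(W(w,E(F_n))\bigr)\geq9^n$.
\end{theorem}
\begin{proof}
Let $N$, $\chi$ and $\tilde w$ be the closure, the class and the lifted loop given by Definition~\ref{D:visible}, and let $3e$ be the covering degree of $\tilde w$. By Lemma~\ref{L:block}, inserting cyclic covers of $E(F_n)$ in $N$ gives a $d$-closure $N_n$ of $W(w,E(F_n))$. It is spin, and the pullback of $\chi$ is acyclic. Write $N_n=A\cup B_n$, where $B_n$ is the $3e$-fold cyclic cover of $E(F_n)$ inserted along $\tilde w$. Since $\chi(\tilde w)$ is odd, $\chi$ is acyclic on $B_n$ and on $\p B_n$, and hence on $A$.

The monodromy of $F$ has period $3$, so $B_0=S^1\times(S^3/Q_8)^\circ$. The subgroup $\langle\gamma\rangle\subset Q_8$ has index two. It defines a double cover
\[
\widehat B_0=S^1\times L^{\circ\circ}\longrightarrow B_0,
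\]
where $L^{\circ\circ}$ is the twice-punctured lens space $S^3/\langle\gamma\rangle$. This cover is trivial over the boundary. Define $\hat\chi$ on $\pi_1(\widehat B_0)=\Z\times\langle\gamma\rangle$ by sending the circle factor to $\chi(\tilde w)$ and $\gamma$ to $1$. It is acyclic. Each of the $n$ loops of $\gamma^{(n)}$ has a lift of degree one to $B_0$ that represents $\gamma$. That lift has in turn two lifts of degree one to $\widehat B_0$, representing $\gamma$ and $\gamma^{-1}$.

Pull $\widehat B_0$ back to a double cover $\widehat B_n\to B_n$. By Lemma~\ref{L:block}, $\hat\chi$ pulls back to an acyclic class on $\widehat B_n$, and $\widehat B_n$ contains $2n$ disjoint copies of $E(K)$ on whose meridians this class is odd. Now attach a copy of $A$ to each of the two boundary components of $\widehat B_n$. The result is a connected double cover of $N_n$, so it is a spin $2d$-closure of $W(w,E(F_n))$. The classes $\chi$ and $\hat\chi$ agree on the boundaries. By Mayer--Vietoris they are restrictions of a class on the union, and this class is acyclic. Lemma~\ref{L:count} gives the bound $3^{2n}$.
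\end{proof}

\subsection{Infinite families}
\begin{proof}[Proof of Theorem~\ref{t:config}]
Let $\Sigma^{(n)}=U_r(w_r,F_n)$, with $w_r$ as in Example~\ref{E:links}. For $r=1$ this is $F_n$. Part (iii) is Corollary~\ref{C:top}. By Lemma~\ref{L:trivial}, each proper sublink of $\Sigma^{(n)}$ is carried to an unlink by a diffeomorphism. Its components therefore bound disjoint smooth $3$--balls, which gives (ii). By Theorem~\ref{T:smooth}, the invariant $\delta_{3\cdot2^r}(E(\Sigma^{(n)}))$ tends to infinity with $n$. Passing to a subsequence on which it is strictly increasing gives (i).

For two spheres meeting twice, take the satellites $(S_1\cup S_2)(w,F_n)$ of Example~\ref{E:twins}. Parts (ii) and (iii) follow as before. A diffeomorphism between two such configurations induces a diffeomorphism of their exteriors that preserves the meridians $\mu_1,\mu_2$ up to sign and order. So the largest value of $\delta_{36}$ on the fillings of the exterior along the classes $\mu_1\pm5\mu_2$ and $\mu_2\pm5\mu_1$ is an invariant of the configuration. By Theorem~\ref{T:smooth} it is at least $9^n$, and we again pass to a subsequence.
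\end{proof}

The same methods give two further families.

\begin{corollary}
\begin{enumerate}
\item For every $2$--knot $K_0$, the topological isotopy class of $K_0\#F$ contains infinitely many smoothly inequivalent knots.
\item If $Y_0$ is a spherical $3$--manifold whose fundamental group has an element of order $4$, then infinitely many pairwise nondiffeomorphic smooth manifolds are homeomorphic to $S^1\times Y_0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The knot $K_0\#F_n$ is the satellite of $K_0$ along a meridian, so (i) follows from Example~\ref{E:sums}, Corollary~\ref{C:top} and Theorem~\ref{T:smooth}. For (ii), let $W_n$ be obtained from $S^1\times Y_0$ by inserting $E(K)$ along $n$ loops representing an element $\gamma_0$ of order $4$. By Theorem~\ref{T:top}, $W_n$ is homeomorphic to $S^1\times Y_0$. Let $d$ be the degree of the cover $S^1\times(S^3/\langle\gamma_0\rangle)\to S^1\times Y_0$. This cover has an acyclic class that is odd on $\gamma_0$. So $\delta_d(W_n)\geq3^n$ by Lemmas~\ref{L:block} and~\ref{L:count}.
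\end{proof}

\section{Group actions}\label{S:actions}
Inserting a knot exterior along loops does not change $S^4$. We can therefore modify a linear action by inserting along an orbit of loops, and read off the change from the fixed spheres.

\begin{proof}[Proof of Theorem~\ref{t:action}]
Let $h\in G$ have fixed set a $2$--sphere $S$, which is unknotted. The singular set of the linear action has dimension two. By general position there is a loop $w$ in the free part of the action that links $S$ once and whose translates are pairwise disjoint. Frame $w$ as in Section~\ref{S:sat}, and use $G$ to carry the framing to the translates. Then $G$ acts smoothly and effectively on $S^4(Gw,E(F_n))$, permuting the inserted blocks freely. By Section~\ref{S:sat} this manifold is the standard $S^4$. Call the action $\psi_n$.

Apply the homeomorphism of Corollary~\ref{C:top} on every inserted block, and the identity elsewhere. This is an equivariant homeomorphism from $\psi_n$ to $\psi_0$.

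To an action $\psi$ assign the largest value of $\delta_6$ on the exterior of a $2$--sphere that is the fixed set of an element of $G$. This number is unchanged by smooth conjugation and by automorphisms of $G$. The fixed set of $h$ under $\psi_n$ is the satellite $S(Gw,F_n)$. Since $w$ generates the fundamental group of $E(S)=S^1\times D^3$, the union $Gw$ is $3$-visible in $E(S)$, as in Example~\ref{E:links}. By Theorem~\ref{T:smooth}, the number assigned to $\psi_n$ is at least $9^n$. So a subsequence of the $\psi_n$ consists of pairwise smoothly inequivalent actions.

For the last statement, let $\Z_k\oplus\Z_l$ act on $S^4\subset\C^2\oplus\R$ by rotating the two complex coordinates separately. The singular set is a pair of spheres meeting at the two poles, and the construction does not alter a neighborhood of it.
\end{proof}

\end{document}
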